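# Yudovich's flow-through problem: uniqueness for arbitrary inflow and outflow, and the sharp regularity of the flux

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the two-dimensional incompressible Euler equations in a smooth bounded domain, with prescribed normal velocity $g$ and prescribed entering vorticity. We prove that solutions with bounded vorticity are unique for every $g\in L^1(0,T;\mathrm{Lip})$, with no assumption on where or when $g$ changes sign. They depend Hölder continuously on all the data, including $g$. We also find the exact regularity threshold. Uniqueness holds for all fluxes with spatial modulus of continuity $r\,\theta(\log\frac1r)$ if and only if $\int^\infty\frac{dp}{p\theta(p)}=\infty$. When the integral converges we construct, in every smooth bounded domain, a continuum of unforced solutions with bounded vorticity that start from rest and have the same boundary data.

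## 1. Introduction

### 1.1 The problem

Let $\Omega\subset\mathbb R^2$ be a bounded connected domain with smooth boundary $\Gamma=\Gamma_0\cup\dots\cup\Gamma_N$, where $\Gamma_0$ is the outer component. Let $\mathbf n$ be the outer normal. We write $a^\perp=(-a_2,a_1)$ and $g^\pm=\max(\pm g,0)$. Yudovich's flow-through problem [2] is
$$\partial_tu+u\cdot\nabla u+\nabla p=0,\quad \operatorname{div}u=0,\qquad u\cdot\mathbf n=g\ \text{ on }\Gamma,\qquad \operatorname{curl}u=\omega_{\rm in}\ \text{ where }g<0 .$$

The *data* are a bounded initial vorticity $\omega_0$, a bounded entering vorticity $\omega_{\rm in}$, initial circulations $c^0\in\mathbb R^N$, and a flux $g\in L^1(0,T;C^{1/2}(\Gamma))$ with $\int_\Gamma g(t)=0$. We set $g(t)=0$ on the null set of times at which a spatial regularity assumption fails. We use the weak formulation of [5].

**Definition.** A *solution* consists of bounded functions $\omega$ on $[0,T]\times\Omega$ and $\omega_{\rm out}$ on $[0,T]\times\Gamma$, with $\omega$ weak-$*$ continuous in time, and a velocity $u(t)\in C(\overline\Omega;\mathbb R^2)$, such that for all $t$ and all $\phi\in C^1([0,T]\times\overline\Omega)$,
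$$\int_\Omega\omega(t)\phi(t)-\int_\Omega\omega_0\phi(0)=\int_0^t\!\!\int_\Omega\omega\,(\partial_s\phi+u\cdot\nabla\phi)+\int_0^t\!\!\int_\Gamma(\omega_{\rm in}g^--\omega_{\rm out}g^+)\phi,\tag{1.1}$$
$$\operatorname{div}u=0,\quad\operatorname{curl}u=\omega,\quad u\cdot\mathbf n=g,\quad\int_{\Gamma_i}u\cdot\mathbf n^\perp=c_i(t)\quad(1\le i\le N),\tag{1.2}$$
$$c_i(t)=c_i^0+\int_0^t\!\!\int_{\Gamma_i}(\omega_{\rm in}g^--\omega_{\rm out}g^+).\tag{1.3}$$

Equation (1.3) is Kelvin's law. The unknown $\omega_{\rm out}$ matters only where $g>0$.

### 1.2 Previous results

For $g=0$, uniqueness with bounded vorticity is Yudovich's theorem [1]. For $g\ne0$, Yudovich [2] proved existence and uniqueness of classical solutions. Weak solutions were constructed by, among others, Mamontov and Uvarovskaya [6] and Bravin and Sueur [7].

Uniqueness with bounded vorticity has long been conjectured; see [5, §1.3]. Yudovich's energy argument fails because the energy of the difference of two solutions can enter through the inlet. To my knowledge, two geometries had been treated.

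* Weigant and Papin [4] proved uniqueness in a rectangle with lateral inlet and outlet.
* Noisette and Sueur [5] proved it in smooth domains when $g\in L^\infty_tC^{1,\alpha}$ has one sign on each component of $\Gamma$.

Both proofs use a second energy estimate built on a mixed Dirichlet–Neumann problem. The sign condition in [5] excludes every nonzero flux in a simply connected domain, such as a disc. Transitions between inflow and outflow on one component, and stability with respect to $g$, are both left open in [5].

Non-uniqueness for the unforced equations in the plane has recently been obtained with *unbounded* vorticity by Choi [12], Coiculescu [13], and Hou, Qin, Song and Zhang [14]. Non-uniqueness also occurs when the entering vorticity is not prescribed [15]. I know of no earlier example for the problem above.

### 1.3 Results

Let $\theta:[1,\infty)\to[1,\infty)$ be continuous and nondecreasing, with $\theta(2p)\le C\theta(p)$. Put $\ell(r)=\log(e+1/r)$ and
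$$\|g\|_\theta=\sup_\Gamma|g|+\sup_{x\ne y}\frac{|g(x)-g(y)|}{|x-y|\,\theta(\ell(|x-y|))}.$$
For $\theta\equiv1$ this is the Lipschitz norm. The dividing condition is
$$\int_1^\infty\frac{dp}{p\,\theta(p)}=\infty.\tag{O}$$
It has the same form as Yudovich's condition for unbounded vorticity [3].

**Theorem 1 (well-posedness).** *Assume (O).*

*(a) For all data with $\int_0^T\|g(t)\|_\theta\,dt<\infty$ there is exactly one solution. Both $|\omega|$ and $|\omega_{\rm out}|$ are bounded by $\max(\|\omega_0\|_\infty,\|\omega_{\rm in}\|_\infty)$, and $\omega$ is given by the Lagrangian formula (3.7).*

*(b) Consider two sets of data for which $\|\omega_0\|_\infty$, $\|\omega_{\rm in}\|_\infty$, $|c^0|$ and $\int_0^T\|g\|_\theta$ are at most $M$. Let*
$$D=\|\omega_{0,1}-\omega_{0,2}\|_{L^1(\Omega)}+\|\omega_{{\rm in},1}g_1^--\omega_{{\rm in},2}g_2^-\|_{L^1((0,T)\times\Gamma)}+|c^{0,1}-c^{0,2}|+\sup_t\|g_1-g_2\|_{C^{1/2}(\Gamma)} .$$
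*If $D\le1$, then*
$$\sup_t\|u_1(t)-u_2(t)\|_{L^\infty(\Omega)}\le\Psi(D),$$
*where $\Psi$ depends only on $\Omega,\theta,T,M$, and $\Psi(D)\to0$ as $D\to0$. For $\theta\equiv1$ one can take $\Psi(D)=CD^\alpha$ with $\alpha>0$.*

Nothing is assumed about the sets $\{g<0\}$, $\{g=0\}$ and $\{g>0\}$, and $g$ need not be continuous in time.

**Theorem 2 (non-uniqueness).** *Assume that (O) fails. For every smooth bounded $\Omega$ and every $T>0$ there are $g$ and $\omega_{\rm in}$ with the following properties.*

* *Both are continuous on $[0,T]\times\Gamma$, vanish at $t=0$, and are $C^\infty$ for $t>0$.*
* *$\sup_t\|g(t)\|_\theta<\infty$, and $g\in C^\infty([0,T];C^\alpha(\Gamma))$ for every $\alpha<1$.*
* *The problem with these boundary data and with $\omega_0=0$, $c^0=0$ has a continuum of solutions. Their total vorticities $\int_\Omega\omega(T)$ take every value in an interval of positive length.*

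*For $\theta(p)=p$ the flux also satisfies $\|g(t)\|_{\rm Lip}\le C/t$.*

Thus uniqueness holds for Lipschitz fluxes and for the modulus $r\log\log\frac1r$. It fails for the modulus $r(\log\log\frac1r)^{1+\gamma}$ for every $\gamma>0$, and hence for log-Lipschitz and Hölder fluxes. Moreover, $L^1_t\mathrm{Lip}$ cannot be replaced by weak-$L^1_t\mathrm{Lip}$. The fluxes in Theorem 2 depend on time, and no claim is made about stationary Hölder fluxes.

The uniqueness proof also allows corners.

**Theorem 3 (convex domains).** *Let $\Omega$ be any bounded convex domain, with (1.2) understood weakly in $L^2$. If a solution has velocity in $L^1(0,T;\text{log-Lip}(\overline\Omega))$, then it is the only solution with its data. No further assumption on $g$ is needed.*

### 1.4 Method

For Theorem 1 we estimate $u_1-u_2$ in $L^\infty$ by duality. We transport the truncated Biot–Savart kernel backward in time and absorb it outside $\Omega$. The key fact, Lemma 3.1, is that absorption does not increase a suitable $BV$ norm, however the trajectories meet the boundary. This is related to the $BV$ estimate of Bardos, le Roux and Nédélec for conservation laws [9]. We mollify the velocity at a scale that grows with time, in the spirit of the losing estimates of Bahouri and Chemin [10].

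For Theorem 2 we use potential flows as controls, as in Coron's work [11]. We build a cycle of controls that reads the sign of a small vortex and produces a much larger vortex of the same sign. Infinitely many cycles accumulate at $t=0$. Cascades from small to large scales also appear in [12–14], where unbounded vorticity drives the amplification. Here the boundary flux drives it.

## 2. The velocity

The doubling property of $\theta$ and the inequality $\ell(sr)\le(1+\log\frac1s)\ell(r)$ give
$$\theta(p)\le Cp^C,\qquad\theta(\ell(sr))\le C\big(1+\log\tfrac1s\big)^C\theta(\ell(r))\quad(0<s\le1).\tag{2.1}$$
Define $\mu(r)=\int_0^r\ell(s)\theta(\ell(s))\,ds$. This function is increasing and concave. By (2.1),
$$r\ell(r)\theta(\ell(r))\le\mu(r)\le Cr\ell(r)\theta(\ell(r)).$$
So (O) is equivalent to the Osgood condition $\int_0^1dr/\mu(r)=\infty$.

Let $G$ be the Dirichlet Green function of $\Delta$ in $\Omega$, and let $K(x,y)=\nabla_x^\perp G(x,y)$. We use the classical facts
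$$|K(x,y)|\le\frac C{|x-y|},\qquad|\nabla_yK(x,y)|\le\frac C{|x-y|^2},\qquad K(x,\cdot)=0\text{ on }\Gamma.\tag{2.2}$$
Also, the $H^1$ and log-Lipschitz norms of $K\omega=\int K(\cdot,y)\omega(y)\,dy$ are at most $C\|\omega\|_\infty$; see [1, 17].

The *potential flow* of $g$ is $U=\nabla h$, where $\Delta h=0$ and $\partial_{\mathbf n}h=g$.

**Lemma 2.1.** *We have $\|U\|_\infty+\|\nabla U\|_{L^1}\le C\|g\|_{C^{1/2}}$ and $|U(x)-U(y)|\le C\|g\|_\theta\,\mu(|x-y|)$.*

*Proof.* The Schauder estimates for the Neumann problem give $\|U\|_{C^s}\le C\|g\|_{C^s}$ for $s=\frac12,\frac32$. Since $U$ is harmonic, $|\nabla U|\le C\|U\|_{C^{1/2}}\operatorname{dist}(\cdot,\Gamma)^{-1/2}$. This proves the first claim.

Let $\|g\|_\theta=1$. Mollify $g$ in arclength at the scales $2^{-j}$ and take successive differences. This gives $g=\sum_{j\ge0}g_j$ with $\int_\Gamma g_j=0$ and $\|g_j\|_{C^k}\le C2^{(k-1)j}\theta(j+1)$ for $k=0,1,2$. The corresponding potential flows satisfy
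$$\|U_j\|_{C^{1/2}}\le C2^{-j/2}\theta(j+1),\qquad\|U_j\|_{C^{3/2}}\le C2^{j/2}\theta(j+1).$$
By interpolation, $\|U_j\|_{C^1}\le C\theta(j+1)$. With $r=|x-y|$ we obtain
$$|U(x)-U(y)|\le C\sum_j\theta(j+1)\min(r,2^{-j/2}r^{1/2})\le C\mu(r).\qquad\square$$

For $1\le i\le N$ let $f_i$ be harmonic, equal to $1$ on $\Gamma_i$ and to $0$ on $\Gamma\setminus\Gamma_i$. The fields $\nabla^\perp f_i$ form a basis of the tangent fields with zero divergence and curl. They are $L^2$-orthogonal to $U$ and to $K\omega$. Let $(H_i)$ be the $L^2$-dual basis. The solution of (1.2) is
$$u=U+K\omega+\sum_i\gamma_iH_i,\qquad\gamma_i=\int_\Omega u\cdot\nabla^\perp f_i=c_i-\int_\Omega\omega f_i.\tag{2.3}$$
Taking $\phi=f_i$ in (1.1) and using (1.3) gives
$$\gamma_i'=-\int_\Omega\omega\,u\cdot\nabla f_i.\tag{2.4}$$

Call a divergence-free field on $\overline\Omega$ *regular* if, for some $b\in L^1(0,T)$ with $b\ge1$,
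$$|u(t,x)|\le b(t),\qquad|u(t,x)-u(t,y)|\le b(t)\,\mu(|x-y|).\tag{2.5}$$
If $\int_0^T\|g\|_\theta<\infty$, then every solution has regular velocity, with $b=C(1+\|g\|_\theta)$. It also satisfies $\|\nabla u(t)\|_{L^1}\le Cb(t)$.

## 3. Linear transport through an arbitrary inlet

In Sections 3 and 4 we assume (O).

### 3.1 A BV estimate that is uniform in the absorption

Let $\rho=\operatorname{dist}(\cdot,\Omega)$. Let $V$ be a smooth nondecreasing function of $\rho$ that equals $\rho^2$ for small $\rho$ and is constant outside a thin tubular neighbourhood of $\overline\Omega$. Then $V\in C^1(\mathbb R^2)$, $V\ge0$, and $V$ vanishes exactly on $\overline\Omega$.

Cutting off the gradient of the signed distance to $\Gamma$ gives a field $E\in C_c^1$ with $|E|\le1$ and $E\cdot\nabla V=|\nabla V|$. Put $\kappa=1+\|\operatorname{div}E\|_\infty$. An integration by parts gives
$$\int_{\mathbb R^2}|\phi||\nabla V|\le\int_{\mathbb R^2}V\big(|\nabla\phi|+\kappa|\phi|\big)\qquad(\phi\in C^1_c(\mathbb R^2)).\tag{3.1}$$
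It is essential that the coefficient of $|\nabla\phi|$ is $1$. Define
$$\|\phi\|_*=\int_{\mathbb R^2}\big(|\nabla\phi|+\kappa|\phi|\big).$$
The trace inequality gives $\int_\Gamma|\phi|\le C\|\phi\|_*$.

**Lemma 3.1.** *Let $v$ be a vector field on $[0,T]\times\mathbb R^2$ with $\int_0^T\|v\|_{C^1}<\infty$, not necessarily divergence free. Let $Y(r;s,x)$ be the position at time $r$ of its trajectory through $x$ at time $s$. For $f\in C_c^1(\mathbb R^2)$, $k>0$ and $0\le s\le t\le T$, put*
$$\phi(s,x)=f(Y(t;s,x))\exp\Big(-k\int_s^tV(Y(r;s,x))\,dr\Big).\tag{3.2}$$
*Then $|\phi|\le\|f\|_\infty$, $\ \partial_s\phi+v\cdot\nabla\phi=kV\phi$, and*
$$\|\phi(s)\|_*\le\exp\Big(3\int_s^t\|Dv\|_\infty\Big)\|f\|_*.\tag{3.3}$$

*Proof.* The first two claims are immediate. Along the trajectory $s\mapsto Y(s;t,a)$, let $p$ and $q$ be the values of $\phi$ and $\nabla\phi$, and let $j=\det D_aY$. Then $p'=kVp$ and $j'=j\operatorname{div}v$. Differentiate the first equation in $a$ and use $\nabla_ap=(D_aY)^{\mathsf T}q$. This gives
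$$q'=-(Dv)^{\mathsf T}q+kVq+kp\nabla V.$$
Therefore
$$\big((|q|+\kappa|p|)j\big)'\ge-3\|Dv\|_\infty(|q|+\kappa|p|)j+k\big(V|q|+\kappa V|p|-|p||\nabla V|\big)j.$$
Integrate in $a$. By (3.1), the last term has a nonnegative integral. Hence $\frac d{ds}\|\phi(s)\|_*\ge-3\|Dv\|_\infty\|\phi(s)\|_*$, which gives (3.3). $\square$

### 3.2 Mollification at a growing scale

Let $u$ be regular. Extend its components to $\mathbb R^2$ by McShane's formula and truncation. After doubling $b$, (2.5) holds on $\mathbb R^2$. By Osgood's theorem the extension has a unique flow $X(r;s,x)$.

Given $A>0$ and $\varepsilon_0>0$, let
$$\varepsilon'(s)=A\,b(s)\,\mu(\varepsilon(s)),\qquad\varepsilon(0)=\varepsilon_0.$$
For fixed $A$, condition (O) implies that $\varepsilon(T)\to0$ as $\varepsilon_0\to0$. Let $v(s)$ be the spatial mollification of $u(s)$ at scale $\varepsilon(s)$. With an absolute constant $C_0$,
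$$\|u-v\|_\infty\le b\mu(\varepsilon)=\frac{\varepsilon'}A,\qquad\|Dv\|_\infty\le C_0\frac{b\mu(\varepsilon)}\varepsilon=\frac{C_0}A\frac{\varepsilon'}\varepsilon.\tag{3.4}$$
We always take $A\ge6C_0$. Then (3.3) gives $\|\phi(s)\|_*\le(\varepsilon(t)/\varepsilon(s))^{1/2}\|f\|_*$. Consequently, for every $k$,
$$\int_0^tb(s)\mu(\varepsilon(s))\|\phi(s)\|_*\,ds\le\frac2A\,\varepsilon(t)\|f\|_*.\tag{3.5}$$

The function $\phi$ and its spatial gradient are continuous, and $\partial_s\phi\in L^1$. By mollification, $\phi$ is admissible in (1.1). Let $(\omega,\omega_{\rm out})$ satisfy (1.1) with some velocity $\bar u$, possibly different from $u$, and flux $g$. Since $V=0$ in $\Omega$,
$$\int_\Omega\omega(t)f=\int_\Omega\omega_0\phi(0)+\int_0^t\!\!\int_\Gamma\omega_{\rm in}g^-\phi+\int_0^t\!\!\int_\Omega\omega\,(\bar u-v)\cdot\nabla\phi-\int_0^t\!\!\int_\Gamma\omega_{\rm out}g^+\phi.\tag{3.6}$$

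The last term will be handled with the following observation.

**Exit property.** *For almost every $(s,x)\in(0,T)\times\Gamma$ with $v(s,x)\cdot\mathbf n(x)>0$, the trajectory $Y(\cdot\,;s,x)$ leaves $\overline\Omega$ immediately after time $s$. The same holds for $u$ and $X$.*

Indeed, both fields satisfy (2.5). So if $s$ is a Lebesgue point of $b$ and of $v(\cdot,x)$, then $Y(s+h;s,x)=x+hv(s,x)+o(h)$, and likewise for $u$.

### 3.3 The linear problem

Call a particle *alive* as long as its trajectory has not left $\overline\Omega$. For $s\le t$, set $f^t(s,x)=f(X(t;s,x))$ if the particle starting from $x$ at time $s$ is alive at time $t$. Otherwise set $f^t(s,x)=0$.

**Proposition 3.2.** *Let $u$ be regular, $g=u\cdot\mathbf n$, and $|\omega_0|,|\omega_{\rm in}|\le M$. Then (1.1) has exactly one bounded solution $(\omega,\omega_{\rm out})$. It is bounded by $M$, and for $f\in C_c^1(\mathbb R^2)$,*
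$$\int_\Omega\omega(t)f=\int_\Omega\omega_0\,f^t(0,\cdot)+\int_0^t\!\!\int_\Gamma\omega_{\rm in}\,g^-f^t.\tag{3.7}$$

Existence and uniqueness for this linear problem are due to Boyer [8], in greater generality. We give a proof because we need (3.7).

*Proof.* Let $\phi\in C^1$ with $\phi(T)=0$. Integrating $(\partial_t+u\cdot\nabla)|\phi|$ gives
$$\int_\Omega|\phi(0)|+\int_0^T\!\!\int_\Gamma g^-|\phi|\le\int_0^T\!\!\int_\Omega|\partial_t\phi+u\cdot\nabla\phi|+\int_0^T\!\!\int_\Gamma g^+|\phi|.$$
So the functional
$$(\partial_t\phi+u\cdot\nabla\phi,\ \phi|_\Gamma)\longmapsto\int_\Omega\omega_0\phi(0)+\int_0^T\!\!\int_\Gamma\omega_{\rm in}g^-\phi$$
is well defined, with norm at most $M$, on a subspace of $L^1(dx\,dt)\times L^1(g^+d\mathcal H^1dt)$. The Hahn–Banach theorem provides $\omega$ and $\omega_{\rm out}$, bounded by $M$, that satisfy (1.1) for $t=T$ and these $\phi$. The weak-$*$ continuous representative of $\omega$ then satisfies (1.1) in full.

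Now take any bounded solution and apply (3.6) with $\bar u=u$. Fix $k$ and let $\varepsilon_0\to0$. The term containing $u-v$ tends to zero by (3.4) and (3.5). Since $\int_0^T\|u-v\|_\infty\to0$, Osgood's lemma gives $Y\to X$ uniformly.

Next let $k\to\infty$. The test functions converge boundedly to $f^t$. By the exit property, $g^+f^t=0$ almost everywhere on $(0,t)\times\Gamma$. This proves (3.7). That formula determines $\omega$, and then (1.1) determines $\omega_{\rm out}g^+$. $\square$

## 4. Proofs of Theorems 1 and 3

### 4.1 Stability and uniqueness

Take two solutions with data as in Theorem 1(b), and denote differences by a tilde. By Proposition 3.2, their vorticities and outgoing traces are bounded by $M$.

Construct $\varepsilon$ and $v$ from $u=u_1$ as in §3.2. The constant $A$ will be fixed below. Assume
$$D\le\varepsilon_0^2,\qquad\varepsilon(T)\le1,\tag{4.1}$$
and define
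$$B=\sup_{t\le T}\frac{\|\tilde u(t)\|_\infty}{\mu(\varepsilon(t))}.$$
This is finite by (2.3), since $\varepsilon\ge\varepsilon_0>0$. The constants $C$ below do not depend on $A$, $B$, $k$ or $\varepsilon_0$.

*Step 1: the vorticity difference in the dual norm.* For $j=1,2$,
$$\|u_j-v\|_{L^\infty(\Omega)}\le(1+B)\,b\mu(\varepsilon),\qquad g_j^+\le(v\cdot\mathbf n)^++(1+B)\,b\mu(\varepsilon).$$
Apply (3.6) to each solution, with the same $\phi$. By the trace inequality and (3.5), the last two terms of (3.6) are together bounded by
$$\frac{C(1+B)}A\,\varepsilon(t)\|f\|_*+M\int_0^t\!\!\int_\Gamma(v\cdot\mathbf n)^+|\phi|.$$
The last integral tends to zero as $k\to\infty$, by the exit property and dominated convergence. Subtracting the two identities gives
$$\Big|\int_\Omega\tilde\omega(t)f\Big|\le D\|f\|_\infty+\frac{C(1+B)}A\,\varepsilon(t)\|f\|_*.\tag{4.2}$$
By approximation, this holds for all compactly supported Lipschitz $f$.

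*Step 2: the Biot–Savart term.* Fix $x\in\Omega$ and write $\varepsilon=\varepsilon(t)$. Let $f$ be a component of $K(x,\cdot)$, multiplied by a standard cutoff that vanishes on $B(x,\varepsilon)$ and equals $1$ outside $B(x,2\varepsilon)$. Extend $f$ by zero outside $\Omega$. By (2.2), $f$ is Lipschitz and
$$\|f\|_\infty\le C/\varepsilon,\qquad\|f\|_*\le C\ell(\varepsilon).$$
The discarded part of the kernel has $L^1$ norm at most $C\varepsilon$. Since $\varepsilon\ell(\varepsilon)\le\mu(\varepsilon)$, (4.1) and (4.2) give
$$\|K\tilde\omega(t)\|_\infty\le C\varepsilon(t)+\frac{C(1+B)}A\,\mu(\varepsilon(t)).\tag{4.3}$$

*Step 3: the remaining terms of (2.3).* Put $F_i=u_1\cdot\nabla f_i$, so that $\|F_i\|_\infty+\|\nabla F_i\|_{L^1}\le Cb$. By (2.4) and an integration by parts,
$$-\tilde\gamma_i'=\int_\Omega\tilde\omega F_i+\int_\Omega\omega_2\,\tilde u\cdot\nabla f_i=\int_\Gamma F_i\,\tilde u\cdot\mathbf n^\perp-\int_\Omega\tilde u\cdot\nabla^\perp F_i+\int_\Omega\omega_2\,\tilde u\cdot\nabla f_i.$$
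Hence $|\tilde\gamma_i'|\le Cb\|\tilde u\|_\infty\le CB\varepsilon'/A$, and so $|\tilde\gamma_i(t)|\le CD+CB\varepsilon(t)/A$. Also $\|\tilde U\|_\infty\le CD$ by Lemma 2.1.

*Step 4: conclusion.* Add these bounds to (4.3) and divide by $\mu(\varepsilon(t))\ge\varepsilon(t)$. We obtain
$$B\le C_1+\frac{C_1(1+B)}A.$$
Fix $A=\max(6C_0,2C_1)$. Then $B\le2C_1+1$, that is,
$$\|\tilde u(t)\|_\infty\le(2C_1+1)\,\mu(\varepsilon(t)).\tag{4.4}$$

If $D=0$, let $\varepsilon_0\to0$. This gives $u_1=u_2$ and proves uniqueness. If $D>0$ is small, take $\varepsilon_0=\sqrt D$. Then (4.1) holds, and (4.4) proves (b). For the remaining values of $D\le1$, the bound $\|\tilde u\|_\infty\le C$ from (2.3) suffices.

If $\theta\equiv1$, then $\mu(r)\le Cr\log\frac1r$ for $r\le1/e$. For small $\varepsilon_0$ it follows that $\varepsilon(T)\le\varepsilon_0^{\exp(-CA\int_0^Tb)}$. This gives the Hölder estimate.

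### 4.2 Existence

Let $M=\max(\|\omega_0\|_\infty,\|\omega_{\rm in}\|_\infty)$. Let $\mathcal S$ be the closed convex set of pairs $(\omega,c)\in C([0,T];H^{-1}(\Omega)\times\mathbb R^N)$ such that
$$|\omega|\le M,\qquad c(0)=c^0,\qquad|c_i(t)-c_i(s)|\le M\int_s^t\!\!\int_\Gamma|g|\quad(s\le t).$$
For such a pair, (2.3) defines a regular field $u$, with $b$ independent of the pair. Proposition 3.2 and (1.3) then define a new pair $(\hat\omega,\hat c)\in\mathcal S$.

By (1.1), $\|\hat\omega(t)-\hat\omega(s)\|_{H^{-1}}\le C\int_s^tb$. Bounded subsets of $L^\infty$ are precompact in $H^{-1}$, so the image of this map is precompact.

Convergence in $\mathcal S$ implies uniform convergence of $u-U$. We can therefore pass to weak-$*$ limits in (1.1) and (1.3), and uniqueness for the linear problem shows that the map is continuous. Schauder's theorem gives a fixed point, which is a solution. Theorem 1 is proved. $\square$

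### 4.3 Proof of Theorem 3

Take $\theta\equiv1$, let $u_1$ be the log-Lipschitz solution, and let $M$ bound the vorticities and boundary traces of both solutions.

If $\Omega$ is convex, then $\rho$ is convex and $\Delta\rho\ge0$. Hence $\int\nabla\rho\cdot\nabla(V|\phi|)\le0$. Since $\nabla\rho\cdot\nabla V=|\nabla V|$, this implies (3.1) with $\kappa=1$. The bounds (2.2) hold in bounded convex domains, by comparison with supporting half-planes; see [16]. The trace inequality and the exit property hold in Lipschitz domains.

Here $\tilde u=K\tilde\omega$ is bounded, and $g_1=g_2=u_1\cdot\mathbf n$ almost everywhere. Steps 1, 2 and 4 of §4.1 use no regularity of $u_2$. They apply with $D=0$ and give $u_1=u_2$. $\square$

## 5. Proof of Theorem 2

We now assume that (O) fails. Theorem 1 and Proposition 3.2 will be used only with $\theta\equiv1$, on time intervals where $g$ is smooth.

Each cycle of the construction begins with a small vortex of sign $\sigma=\pm1$ near the wall. The boundary data do not depend on $\sigma$. They act in five phases.

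1. **Inject** a row of thin vortex filaments, in pairs of opposite sign.
2. **Wait** while the old vortex shifts the row slightly in the direction $\sigma$.
3. **Stretch** the row along the wall, which magnifies the shift.
4. **Filter** the row by alternating suction and blowing. Exactly the filaments of sign $\sigma$ survive.
5. **Lift** the survivors away from the wall.

The exact threshold is reached because, in phase 3, a flux with bounded Lipschitz norm produces a logarithmically large strain.

### 5.1 Coordinates and kernel estimates

Let $\hat\Omega\supset\Omega$ be the simply connected domain bounded by $\Gamma_0$. Choose a conformal map $\Phi$ of $\hat\Omega$ onto the upper half-plane, with $|\Phi'|=1$ at the boundary point sent to $0$. By the Kellogg–Warschawski theorem, $\Phi$ is smooth up to the boundary with $\Phi'\ne0$, except at the point sent to infinity.

We use $z=(z_1,z_2)=\Phi(x)$ as coordinates and write $\xi$ for the coordinate on the real axis. Let $B_r^+=\{|z|\le r,\ z_2\ge0\}$. Fix a small $r_0\le\frac12$ such that $B_{2r_0}^+$ does not meet the holes of $\Omega$. In these coordinates, the flow with stream function $\psi$ has velocity $J\nabla^\perp\psi$, and the area element is $J^{-1}dz$. Here $J=|\Phi'|^2\circ\Phi^{-1}$ is smooth and positive, with $J(0)=1$.

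We identify a vorticity with the measure $\omega\,dx$. If it is supported in $B_{r_0}^+$ and the circulations vanish, then in $B_{r_0}^+$ the field $u-U$ is $\mathcal K\omega(z)=\int\mathcal K(z,z')\,d\omega(z')$, where
$$\mathcal K(z,z')=\frac{J(z)}{2\pi}\Big(\frac{(z-z')^\perp}{|z-z'|^2}-\frac{(z-\bar z')^\perp}{|z-\bar z'|^2}\Big)+\text{a smooth function}.$$
Indeed, the difference between $G$ and the Green function of the half-plane is bounded near $(0,0)$, harmonic in each variable, and zero when either variable is real. It is therefore smooth there, by reflection. The other terms of (2.3) have the smooth kernel $-\sum_iH_i(x)f_i(y)$.

In particular, $|\mathcal K|\le C|z-z'|^{-1}$ and $|\nabla_{z'}\mathcal K|\le C|z-z'|^{-2}$. Let $\mathsf m,\mathsf m^\pm$ be measures on $B_{r_0}^+$ with densities bounded by $a$, and let $0<h<1$. We have the following estimates.

* **(K1)** $|\mathcal K\mathsf m|\le C(a\|\mathsf m\|_{L^1})^{1/2}$.
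* **(K2)** If $\mathsf m$ is supported in $\{z_2\le h\}$, then $|\mathcal K\mathsf m|\le Cah\ell(h)$.
* **(K3)** If $\mathsf m^\pm$ are the images of one positive measure under maps $X^\pm$ with $|X^+-X^-|\le h$, then $|\mathcal K\mathsf m^+-\mathcal K\mathsf m^-|\le Cah\ell(h)$.
* **(K4)** If $h\to0$, $z=o(h)$ and $z'=he_2+o(h)$, then $\mathcal K(z,z')=(e_1+o(1))/(\pi h)$.

Estimates (K1) and (K2) follow by integrating $|z-z'|^{-1}$, and (K4) follows from the formula for $\mathcal K$. For (K3), the set where $|z-X^+|\le2h$ contributes at most $Cah$. On its complement, use $|\mathcal K(z,X^+)-\mathcal K(z,X^-)|\le Ch|z-X^+|^{-2}$.

### 5.2 Scales

Put
$$\delta_n=\exp\big(-(3/2)^n\big),\qquad\tau_n=\frac1{\theta((3/2)^n)},\qquad m_n=\frac{\pi^2\delta_n^{25}}{2000\,\tau_{n-1}}.$$
Since (O) fails, $\sum\tau_n<\infty$. By (2.1), $1/\tau_n\le C(\log\frac1{\delta_n})^C$.

Let $t_n=1004\sum_{k\ge n}\tau_k$. Cycle $n$ occupies the interval $[t_{n+1},t_n]$, so cycle $n+1$ precedes cycle $n$. Phase 2 of cycle $n$ lasts $1000\tau_n$, and each of the other four phases lasts $\tau_n$.

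We use the cycles $n\ge n_0$, where $n_0$ is large and $t_{n_0}\le T$. We set $g=\omega_{\rm in}=0$ at $t=0$ and for $t\ge t_{n_0}$.

Within cycle $n$ we write
$$\delta=\delta_n,\quad\tau=\tau_n,\quad\eta=\delta^{20},\quad\lambda=\delta^{36},\quad S=16\log\tfrac1\delta,\quad Q=B^+_{10\delta^4}.$$
Then
$$\delta_{n+1}=\delta^{3/2},\qquad e^S\lambda=\eta,\qquad\frac{m_{n+1}}{\pi\delta_{n+1}}=\frac{\pi\lambda}{2000\,\tau}.\tag{5.1}$$
Constants are independent of $n$. The symbol $o(1)$ refers to $n\to\infty$, uniformly in time and over all particles.

### 5.3 The flux

Let $P\beta$ denote the Poisson extension of $\beta\in C_c^\infty(\mathbb R)$. Fix an even cutoff $\zeta\in C_c^\infty(\mathbb R;[0,1])$ that equals $1$ on $[-1,1]$. Fix an odd smooth function $\beta_*$, supported in $\{1\le|\xi|\le2\}$, with $\frac2\pi\int\beta_*(\xi)\xi^{-3}d\xi=-1$. By the Poisson formula,
$$P\beta_*(z)=-z_1z_2+O(|z|^3),$$
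and all derivatives of $P\beta_*$ are bounded. Define
$$\beta_1=\delta^4\xi\zeta(\xi),\quad\beta_2=0,\quad\beta_3=16\int_{\delta^3}^{\delta^2}r\,\beta_*(\xi/r)\,dr,\quad\beta_4=\eta^2\zeta(\xi)\sin\frac\xi\eta,\quad\beta_5=\delta\,\xi\zeta(\xi).$$

Fix $\chi\in C^\infty(\mathbb R)$, positive on $(0,1)$, zero elsewhere, and with integral $1$. Put $\chi_j(t)=\tau^{-1}\chi((t-s_j)/\tau)$, where $s_j$ is the starting time of phase $j$. In phase $j$ let
$$U=\chi_j(t)\,\nabla^\perp(P\beta_j\circ\Phi),\qquad g=U\cdot\mathbf n.$$
The field $U$ is smooth up to the boundary and is a harmonic gradient in $\hat\Omega$. So $\int_\Gamma g=0$, and $U$ is the potential flow of $g$. On $\Gamma_0$,
$$g\,d\mathcal H^1=-\chi_j(t)\beta_j'(\xi)\,d\xi.\tag{5.2}$$

**Regularity of $g$.** We have $\|\beta_j\|_{C^1}\le C\delta$ and $\|\beta_j''\|_\infty\le C$. For $j=3$ the second bound holds because $\beta_3''=16\int\beta_*''(\xi/r)\frac{dr}r$, where the integrand vanishes unless $|\xi|/2\le r\le|\xi|$. On the boundaries of the holes, all derivatives of $P\beta_j$ are $O(\delta)$. Hence during cycle $n$,
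$$\|g(t)\|_\infty\le C\delta/\tau,\qquad\|g(t)\|_{\rm Lip}\le C/\tau.$$
Since $1/\tau\le\theta(\ell(\delta))$, for $r=|x-y|$ we get
$$|g(t,x)-g(t,y)|\le C\theta(\ell(\delta))\min(r,\delta)\le Cr\,\theta(\ell(r)).$$
The last step uses monotonicity for $r\le\delta$ and (2.1) for $r>\delta$. So $\sup_t\|g(t)\|_\theta<\infty$.

In the same way, $\|\partial_t^kg\|_{C^\alpha}\le C_k\delta^{1-\alpha}\tau^{-k-1}\to0$. Thus $g\in C^\infty([0,T];C^\alpha)$ for every $\alpha<1$. If $\theta(p)=p$, then $t_n=3012\,\tau_n$, so $\|g(t)\|_{\rm Lip}\le C/t$.

**The flows near the origin.** In the coordinates $z$ we have $U=\chi_jW_j$, with $W_j=J\nabla^\perp P\beta_j$. On $B_{r_0}^+$,
$$W_1=\delta^4(e_2+O(|z|)),\quad|DW_1|\le C\delta^4,\quad|W_3|\le C\delta^2,\quad|W_4|\le C\eta,\quad W_5=\delta(e_2+O(|z|)).\tag{5.3}$$
On $Q$,
$$DW_3=S\begin{pmatrix}1&0\\0&-1\end{pmatrix}+O(\delta),\qquad W_3(0)=0,\qquad W_3\cdot e_2=0\ \text{ where }z_2=0,\tag{5.4}$$
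$$W_4(z)=\eta\big(\mathsf w(z/\eta)+O(\delta)\big),\qquad\text{where }\ \mathsf w(z)=e^{-z_2}(\sin z_1,\cos z_1).\tag{5.5}$$

We verify these claims. For $W_1$ and $W_5$, the function $P(\xi\zeta)$ is odd in $z_1$, so its gradient at $0$ is $e_1$.

For $W_3$, we have $P\beta_3(z)=16\int_{\delta^3}^{\delta^2}r\,P\beta_*(z/r)\,dr$. Its gradient is $O(\delta^2)$ and vanishes at $0$. Its Hessian at $0$ is that of $-Sz_1z_2$, and its third derivatives are $O(\delta^{-3})$. The factor $J$ changes $DW_3$ by $O(S\delta^4)$ on $Q$. Finally, $\beta_3=0$ on $[-\delta^3,\delta^3]$.

For $W_4$, the function $P\beta_4-\eta^2e^{-z_2/\eta}\sin(z_1/\eta)$ is harmonic, bounded by $2\eta^2$, and zero on $[-1,1]$. By reflection, its gradient is $O(\eta^2)$ on $B_{r_0}^+$.

### 5.4 The entering vorticity

Let $t_*$ be the end of phase 3. Fix a nonzero $F_*\in C_c^\infty(B(0,\frac1{100});[0,1])$. With $p_j=(2\pi j,\frac12)$, put
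$$F(z)=a\sum_{2\pi|j|\le\delta^{-16}}F_*(z/\eta-p_j).$$
Choose $a>0$ so that $\int FJ^{-1}dz=m_n$. This integral is comparable to $a\delta^{24}$, so $a\le C\delta/\tau_{n-1}\le\delta^{1/2}$ for large $n$.

Follow a point of $\operatorname{supp}F$ backward from time $t_*$ along the potential flow $U$. While it is in $Q$, (5.4) gives
$$W_3\cdot e_1=Sz_1+O(\delta^5),\qquad W_3\cdot e_2=-(S+O(\delta))z_2.$$
Going backward through phase 3, $|z_1|$ therefore stays below $2\delta^4$, and $z_2$ increases by the factor $\delta^{-16}(1+O(\delta))$. The resulting height lies in $[0.4\,\delta^4,0.6\,\delta^4]$. The point does not move in phase 2. By (5.3), it then reaches the wall transversally, at an interior time $s$ of phase 1 and at a point $\xi$. The whole trajectory lies in $B^+_{4\delta^4}$.

Denote this *reference trajectory* by $Y(t;s,\xi)$. Put $w(s,\xi)=F(Y(t_*;s,\xi))$ at the pairs $(s,\xi)$ so obtained, and $w=0$ elsewhere. By transversality, $w$ is smooth and compactly supported. Also $0\le w\le a$. The flow of $U$ preserves area, so by (5.2) the measure
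$$d\nu=w(s,\xi)\,\delta^4\chi_1(s)\,d\xi\,ds$$
has mass $m_n$. In cycle $n$ we prescribe
$$\omega_{\rm in}(s,\xi)=w\big(s,\xi+\tfrac\pi2\lambda\big)-w\big(s,\xi-\tfrac\pi2\lambda\big)$$
on $\Gamma_0$, and $\omega_{\rm in}=0$ on the other components. Since $|\omega_{\rm in}|\le\delta^{1/2}$, this function is continuous at $t=0$.

Each label $(s,\xi)\in\operatorname{supp}\nu$ thus gives two *new particles*. The one with sign $q=\pm1$ enters at time $s$ at the point $\xi-q\frac\pi2\lambda$. We write $X^q(t)$ for its trajectory under the true velocity $u$.

In phase 1 the flux density (5.2) does not depend on $\xi\in[-1,1]$. So (3.7) shows that, during the cycle,
$$\omega=\omega_{\rm old}+\mathsf m^+-\mathsf m^-.\tag{5.6}$$
Here $\omega_{\rm old}$ is the transport of $\omega(t_{n+1})$. The measure $\mathsf m^q$ is the image under $X^q(t)$ of $\nu$, restricted to those labels whose particle of sign $q$ has entered and is alive. It solves the linear problem with zero initial value and entering value $w(s,\xi+q\frac\pi2\lambda)$. By Proposition 3.2, its density is at most $a$.

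### 5.5 One cycle

Say that a solution is in *state $(n,\sigma)$*, with $\sigma=\pm1$, if at time $t_n$ its circulations $c_i$ vanish and
$$|\omega|\le1,\qquad\operatorname{supp}\omega\subset\{|z-\delta_ne_2|\le\delta_n^{5/4}\},\qquad\int_\Omega|\omega|\le2m_n,\qquad\Big|\int_\Omega\omega-\sigma m_n\Big|\le\delta_nm_n.$$

**Proposition 5.1.** *For all large $n$, a solution on $[t_{n+1},t_n]$ that starts in state $(n+1,\sigma)$ ends in state $(n,\sigma)$.*

*Proof.* **Step 1: localization.** By Theorem 1, $|\omega|,|\omega_{\rm out}|\le1$. So the circulations and $u-U$ are bounded uniformly in $n$. By (5.3), a living particle that starts near $0$ moves at most $C(\delta+\tau)=o(1)$ during the cycle. Hence $\omega$ stays supported in $B^+_{r_0/2}$. Testing (1.1) with a cutoff around $\Gamma_i$ shows that $c_i$ stays zero. Thus $u=U+\mathcal K\omega$ in $B_{r_0}^+$.

Since $\|\omega\|_{L^1}\le2m_{n+1}+2m_n\le\delta^{24}$, (K1) gives
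$$|\mathcal K\omega|\le C\delta^{12}.\tag{5.7}$$
By (5.3) and (5.7), the old vorticity moves at most $C\delta^2=o(\delta_{n+1})$ in phases 1–4. It therefore stays alive, within $o(\delta_{n+1})$ of $\delta_{n+1}e_2$. By (K4) and (5.1),
$$\mathcal K\omega_{\rm old}=\frac{\pi\lambda}{2000\,\tau}\big(\sigma e_1+o(1)\big)\qquad\text{on }Q,\text{ in phases 1–4}.\tag{5.8}$$

We also note that no trajectory can leave $\overline\Omega$ through an open arc during a time interval in which $g\le0$ on that arc. Indeed, comparing the extended velocity with its value at the nearest boundary point gives $\frac d{dt}\rho(X)\le C_n\,\rho(X)\ell(\rho(X))$, and Osgood's lemma keeps $\rho(X)=0$. By (5.2), this applies to $|\xi|<\delta^3$ in phases 1–3 and to $|\xi|<1$ in phase 5.

**Step 2: phases 1–3.** Let $L(t)=\exp\big(S\int_{-\infty}^t\chi_3\big)$. Then $L=1$ in phases 1 and 2, $L$ is nondecreasing, and $\lambda L(t_*)=\eta$. For a label $(s,\xi)$ and $s\le t\le t_*$, put
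$$Z^q(t)=\frac{X^q(t)-Y(t;s,\xi)}{\lambda L(t)},\qquad\text{so that}\quad Z^q(s)=-q\frac\pi2e_1.$$

Suppose that, up to some time, $|Z^q|\le5$ for all particles that have entered. These particles then lie in $B^+_{5\delta^4}\subset Q$, and they are alive by Step 1. The two particles with a given label enter at the same time and satisfy $|X^+-X^-|\le10\lambda L$. By (K3),
$$|\mathcal K\mathsf m^+-\mathcal K\mathsf m^-|\le Ca\,\lambda L\log\tfrac1\delta=o(\lambda L).$$
By (5.3), (5.4) and the convexity of $Q$,
$$U(X^q)-U(Y)=\Big[\frac{L'}L\begin{pmatrix}1&0\\0&-1\end{pmatrix}+O(\delta/\tau)\Big](X^q-Y).$$
Combining these estimates with (5.6) and (5.8), we find that the components of $Z^q$ satisfy
$$\frac{dZ_1^q}{dt}=\frac{\sigma\pi}{2000\,\tau L}+\frac{o(1)}\tau,\qquad\frac{dZ_2^q}{dt}=-2\frac{L'}LZ_2^q+\frac{o(1)}\tau.$$
The three phases last $1002\,\tau$ in total, and $L'\ge0$. Hence
$$Z^q(t)=\frac\pi2\Big(-q+\frac\sigma{1000\,\tau}\int_s^t\frac{dr}{L(r)}\Big)e_1+o(1).$$
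In particular $|Z^q|\le4$. By continuity, the assumption $|Z^q|\le5$ therefore holds up to time $t_*$.

At $t=t_*$ the integral lies between $1000\tau$ and $1002\tau$. So
$$\Big|Z^q(t_*)-(\sigma-q)\frac\pi2e_1\Big|\le\frac\pi{1000}+o(1).$$
Also, $Y(t_*;s,\xi)/\eta$ is within $\frac1{100}$ of some $p_j$. For large $n$ we conclude that
$$\Big|\frac{X^q(t_*)}\eta-p_j-(\sigma-q)\frac\pi2e_1\Big|\le\frac1{50}.\tag{5.9}$$

**Step 3: phase 4.** By (5.3) and (5.7), the living new particles remain in $Q$. Suppose that, up to some time, all of them have height at most $2\eta$. Then (K2) gives $|\mathcal K\mathsf m^\pm|\le Ca\eta\ell(\eta)=o(\eta)$. By (5.5) and (5.8), the rescaled position $\mathsf X=X^q/\eta$ of a living particle satisfies
$$\frac{d\mathsf X}{dt}=\chi_4(t)\,\mathsf w(\mathsf X)+\frac{o(1)}\tau.$$

Put $r=\int_{t_*}^t\chi_4\in[0,1]$. Without the error term, the solution starting from $p_j+(\sigma-q)\frac\pi2e_1$ moves vertically. Its height is
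$$\log(e^{1/2}+r)\quad\text{if }q=\sigma,\qquad\qquad\log(e^{1/2}-r)\quad\text{if }q=-\sigma.$$
The first height stays in $[\frac12,1]$. The second stays in $[-\frac12,\frac12]$ and ends below $-\frac25$.

The field $\mathsf w$ is $2$-Lipschitz on $\{z_2\ge-\frac12\}$. By (5.9) and Gronwall's lemma, $\mathsf X$ stays within $e^2(\frac1{50}+o(1))<\frac15$ of this model solution as long as the particle is alive. So all heights are at most $\frac65\eta$, and by continuity our assumption holds throughout the phase.

If $q=\sigma$, the height stays above $\frac3{10}\eta$, and the particle survives. If $q=-\sigma$, a particle still alive at the end of the phase would have negative height, which is impossible. At the end of phase 4, therefore, $\mathsf m^{-\sigma}=0$ and $\mathsf m^\sigma$ has mass $m_n$.

**Step 4: phase 5.** At the start of this phase, all the vorticity lies in $B^+_{2\delta^{3/2}}$. None of it leaves, by Step 1. By (5.3) and (5.7), each particle is displaced by $\delta e_2+O(\delta^2)$. So at time $t_n$ the support lies within $\delta^{5/4}$ of $\delta e_2$. Finally,
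$$\omega(t_n)=\omega_{\rm old}+\sigma\,\mathsf m^\sigma,\qquad\|\omega_{\rm old}\|_{L^1}\le2m_{n+1}\le\delta\,m_n.$$
The solution is in state $(n,\sigma)$. $\square$

### 5.6 Passage to $t=0$

Take $n_0$ so large that all the above holds for $n\ge n_0$. For $k>n_0$, let $\omega^k_*$ be the multiple of the indicator function of $\{|z-\delta_ke_2|\le\delta_k^{5/4}\}$ that has integral $m_k$. Then $0\le\omega_*^k\le1$.

For $\sigma\in[-1,1]$, solve the problem on $[t_k,T]$ with the boundary data constructed above, zero initial circulations, and initial vorticity $\sigma\omega_*^k$. For $\sigma=\pm1$ the solution starts in state $(k,\sigma)$. By Proposition 5.1 it reaches state $(n_0,\sigma)$. Since $g=0$ after time $t_{n_0}$,
$$\sigma\int_\Omega\omega(T)\ge\frac{m_{n_0}}2\qquad(\sigma=\pm1).$$

By Theorem 1(b), the quantity $\int_\Omega\omega(T)=\int_\Gamma u(T)\cdot\mathbf n^\perp$ is continuous in $\sigma\in[-1,1]$. Fix any real $I$ with $|I|\le m_{n_0}/2$. For each $k$, the intermediate value theorem gives a solution $(\omega^k,\omega^k_{\rm out},u^k)$ on $[t_k,T]$, with circulations $c^k$, such that
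$$|\omega^k|,|\omega_{\rm out}^k|\le1,\qquad c^k(t_k)=0,\qquad\|\omega^k(t_k)\|_{L^1}\le m_k,\qquad\int_\Omega\omega^k(T)=I.$$

Extend $\omega^k$ and $c^k$ to $[0,t_k]$ as constants in time, and extend $\omega^k_{\rm out}$ by zero. Since $g$ is bounded in $C^{1/2}(\Gamma)$, the velocities are uniformly bounded. So the pairs $(\omega^k,c^k)$ are uniformly Lipschitz in time with values in $H^{-1}\times\mathbb R^N$.

As in §4.2, a subsequence converges in $C([0,T];H^{-1}\times\mathbb R^N)$. Along it, the velocities converge uniformly, and we may assume that $\omega_{\rm out}^k$ converges weak-$*$. We pass to the limit in (1.1)–(1.3), written on $[t_k,t]$. Since $t_k\to0$ and $m_k\to0$, the limit is a solution on $[0,T]$ with $\omega_0=0$ and $c^0=0$. It satisfies $\int_\Omega\omega(T)=I$.

The data do not depend on $I$, and different values of $I$ give different solutions. Theorem 2 is proved. $\square$

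## References

[1] V. I. Yudovich, *Non-stationary flows of an ideal incompressible fluid*, Zh. Vychisl. Mat. Mat. Fiz. 3 (1963), 1032–1066.

[2] V. I. Yudovich, *A two-dimensional non-stationary problem on the flow of an ideal incompressible fluid through a given region*, Mat. Sb. 64(106) (1964), 562–588. Announced in Dokl. Akad. Nauk SSSR 146 (1962), 561–564.

[3] V. I. Yudovich, *Uniqueness theorem for the basic nonstationary problem in the dynamics of an ideal incompressible fluid*, Math. Res. Lett. 2 (1995), 27–38.

[4] W. Weigant (V. A. Vaigant) and A. A. Papin, *On the uniqueness of the solution of the flow problem with a given vortex*, Math. Notes 96 (2014), 871–877.

[5] F. Noisette and F. Sueur, *Uniqueness of Yudovich's solutions to the 2D incompressible Euler equation despite the presence of sources and sinks*, Rev. Mat. Iberoam. 39 (2023), 731–760; arXiv:2106.11556.

[6] A. E. Mamontov and M. I. Uvarovskaya, *On the global solvability of the two-dimensional through-flow problem for the Euler equations with unbounded vorticity at the entrance*, Vestn. Novosib. Gos. Univ. Ser. Mat. Mekh. Inform. 11:4 (2011), 69–77.

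[7] M. Bravin and F. Sueur, *Existence of weak solutions to the two-dimensional incompressible Euler equations in the presence of sources and sinks*, arXiv:2103.13912.

[8] F. Boyer, *Trace theorems and spatial continuity properties for the solutions of the transport equation*, Differential Integral Equations 18 (2005), 891–934.

[9] C. Bardos, A. Y. le Roux and J.-C. Nédélec, *First order quasilinear equations with boundary conditions*, Comm. Partial Differential Equations 4 (1979), 1017–1034.

[10] H. Bahouri and J.-Y. Chemin, *Équations de transport relatives à des champs de vecteurs non-lipschitziens et mécanique des fluides*, Arch. Rational Mech. Anal. 127 (1994), 159–181.

[11] J.-M. Coron, *On the controllability of 2-D incompressible perfect fluids*, J. Math. Pures Appl. 75 (1996), 155–188.

[12] H. Choi, *Nonuniqueness of solutions to 2D incompressible Euler equations with unbounded vorticity*, arXiv:2610.37653.

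[13] M. P. Coiculescu, *Non-uniqueness of weak solutions to the unforced two-dimensional Euler equations with vorticity in $L^1\cap L^p$*, Parts I and II, arXiv:2610.30655 and arXiv:2611.10211.

[14] T. Y. Hou, X. Qin, P. Song and W. Zhang, *A sharp uniqueness–nonuniqueness dichotomy for neutral vortex arrays in 2D Euler equations*, arXiv:2610.40552; *Nonuniqueness of the 2D Euler evolutions with $L^1\cap L^p$ vorticity*, arXiv:2610.40553.

[15] I. Kukavica, W. Ożański and Q. Xu, *Gevrey instability in the inviscid inflow-outflow problem*, arXiv:2607.04604.

[16] S. J. Fromm, *Potential space estimates for Green potentials in convex domains*, Proc. Amer. Math. Soc. 119 (1993), 225–233.

[17] C. Marchioro and M. Pulvirenti, *Mathematical Theory of Incompressible Nonviscous Fluids*, Springer, 1994.
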